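# Single-Exponential Obstructions for the $k$-Apices of Minor-Closed and Immersion-Closed Graph Classes

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\mathcal C$ be a minor-closed graph class, and let $\mathcal A_k(\mathcal C)$ consist of the graphs that fall into $\mathcal C$ after at most $k$ vertex deletions. I. Adler, M. Grohe and S. Kreutzer showed that the minor obstructions of $\mathcal A_k(\mathcal C)$ can be computed. I. Sau, G. Stamoulis and D. M. Thilikos bounded their size by a tower of four exponentials in a polynomial of $k$, or of two when $\mathcal C$ excludes an apex graph. We remove the tower: for every $\mathcal C$, these obstructions have $2^{O(k^9\log k)}$ vertices. The same bound holds for the immersion obstructions of the graphs that are $k$ edge deletions away from an immersion-closed class. The proofs use no flat walls. They rest on the Unique Linkage Theorem, applied only to linkages whose order does not depend on $k$.

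**Keywords:** Minors, Immersions, Obstructions, Unique Linkage Theorem, Path-width

## 1 Introduction

By the theorems of N. Robertson and P. Seymour [15, 17], a graph class that is closed under minors, or under immersions, is described by finitely many obstructions. Their proofs give no bound on the size of these obstructions. A line of work going back to M. Fellows and M. Langston [7] therefore asks what happens to the obstructions when a new class is built from known ones.

Two such constructions have been central. The first is the union of two classes. Its obstructions were shown to be computable by I. Adler, M. Grohe and S. Kreutzer for minors [1], and by A. Giannopoulou, I. Salem and D. Zoros for immersions [10]. The second is the class $\mathcal A_k(\mathcal C)$ of *$k$-apices* of a minor-closed class $\mathcal C$, that is, the graphs that belong to $\mathcal C$ after the deletion of at most $k$ vertices. It contains the yes-instances of problems such as Vertex Cover, Feedback Vertex Set and Planarization.

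The obstructions of $\mathcal A_k(\mathcal C)$ are also computable [1], but their size is poorly understood. Polynomial bounds come from kernelization when $\mathcal C$ excludes a planar graph [8]. For general $\mathcal C$, I. Sau, G. Stamoulis and D. M. Thilikos [18] proved the bound
$$2^{2^{2^{2^{\mathrm{poly}(k)}}}},$$
where the degree of the polynomial depends on $\mathcal C$. They obtained $2^{2^{\mathrm{poly}(k)}}$ when $\mathcal C$ excludes an apex graph. Their proof first bounds the tree-width of an obstruction, using a homogeneous flat wall, and then spends two exponentials to pass from tree-width to size. Wall homogenization has since been made polynomial [11], which concerns only the first step. To our knowledge, a single-exponential bound has remained open even when $\mathcal C$ is the class of planar graphs.

For immersions, the corresponding construction deletes $k$ edges. A linear bound is known when the obstructions of $\mathcal C$ are connected and one of them is planar and subcubic [9]. We know of no explicit bound for general $\mathcal C$.

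In this paper we prove the bound $2^{O(k^9\log k)}$ in both settings and for every class $\mathcal C$ (Theorems 4 and 5). Only the hidden constant depends on $\mathcal C$.

Our starting point is the idea of [10]. A graph that is minimal subject to containing prescribed patterns carries a unique linkage, so the Unique Linkage Theorem bounds its width, and the line graph transfers this to immersions. Applied directly to an obstruction of $\mathcal A_k(\mathcal C)$, this would involve a number of paths growing with $k$, and the bound of that theorem is exponential in the number of paths (see [4]). We apply it instead to a single forbidden pattern. The conclusion is that the vertices used by *every* copy of the pattern are arranged along a path decomposition of constant width. We use this fact twice. It first shows that the small separations of an obstruction cannot branch repeatedly. It then shows that the minimum solutions cannot form a large sunflower. Since every vertex of an obstruction lies in a minimum solution, the bound follows. We also shorten linked sequences of separations, a technique that originates in the work of R. Thomas [19] and J. Lagergren [14].

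Section 2 collects the definitions and the results that we quote. Section 3 derives the consequence of the Unique Linkage Theorem described above. Section 4 proves the bound for minors, and Section 5 proves it for immersions.

## 2 Preliminaries

### 2.1 Basics

Graphs are finite, and they are simple except in Section 5. For a vertex set $X$, we write $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$, and $N[X]=X\cup N(X)$. A *model* of a graph $J$ in $G$ is a family of disjoint connected *branch sets* $(B_x)_{x\in V(J)}$ such that an edge joins $B_x$ and $B_y$ whenever $xy\in E(J)$. An *obstruction* of a minor-closed class is a minor-minimal graph outside the class.

Until Section 5 we fix a minor-closed class $\mathcal C$ that is non-empty and omits some graph. It has finitely many obstructions [15], and a minimal model of a fixed graph is a subdivision of a graph of bounded size. Hence there is a finite family $\mathcal F$ such that $G\notin\mathcal C$ if and only if $G$ contains a subdivision of a member of $\mathcal F$. We call such a subdivision a *witness*. A *transversal* of $G$ is a vertex set that meets every witness.

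We fix $h\ge |V(F)|+|E(F)|$ for all $F\in\mathcal F$. All constants hidden in the $O$-notation are computable from $h$. Parameters that appear inside a logarithm are assumed to be at least $2$.

We use the Sunflower Lemma [6]: among more than $s!\,m^s$ sets of size at most $s$, there are $m$ whose pairwise intersections are all equal.

### 2.2 Width and Linkages

We denote tree-width and path-width by $\mathbf{tw}$ and $\mathbf{pw}$. A *linkage* is a set of vertex-disjoint paths, possibly trivial. Two linkages are *equivalent* if they join the same pairs of vertices. A linkage is *unique* if all linkages equivalent to it have the same vertex set.

**Theorem 1** (The Unique Linkage Theorem [13, 16]). *There is a computable function $w_0$ such that, if $G$ has a unique linkage $L$ of at most $p$ paths with $V(L)=V(G)$, then $\mathbf{tw}(G)\le w_0(p)$.*

Let $Y\subseteq V(G)$. A *path decomposition of $(G,Y)$* is a path decomposition of an induced subgraph $H$ with $Y\subseteq V(H)$, such that the neighbourhood of every component of $G-V(H)$ lies in a bag. We assign each such component to one such bag. The least possible width is denoted by $\mathbf{pw}(G,Y)$. Notice that the bags met by a connected subgraph of $G$ form an interval.

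**Theorem 2** ([12]). *Let $T$ be a tree. If $G$ has no model of $T$ in which every branch set meets $Y$, then $\mathbf{pw}(G,Y)\le 2|V(T)|-2$.*

The next statement is a consequence of the existence of $(\theta+1)$-lean tree decompositions. The *adhesion* of a tree decomposition is the maximum size of the intersection of two adjacent bags.

**Theorem 3** ([3]; see also [2, 5]). *For every $\theta$, every graph has a tree decomposition of adhesion at most $\theta$ such that, for every bag $\beta$ and every vertex set $W$ with $|N(W)|\le\theta$,*
$$|N[W]\cap\beta|\le\theta\quad\text{or}\quad|\beta\setminus W|\le\theta .$$

In a rooted tree decomposition, let $X_t$ be the set of vertices that occur in the subtree of $t$ but not in the bag of the parent of $t$. For the root, $X_t=V(G)$. In Theorem 3 we may assume that, for each non-root node $t$, the set $X_t$ is connected and meets the bag of $t$. This is the usual normalization: going down from the root, split each subtree according to the components of $X_t$, and discard nodes that introduce no vertex. Bags and adhesions only shrink.

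### 2.3 Chains

**Definition 1.** *A $\theta$-chain of length $n$ is a sequence $X_0\subsetneq\dots\subsetneq X_n$ of vertex sets with $|N(X_i)|\le\theta$ for all $i$. It is linked if all the sets $N(X_i)$ have the same size $r$, and $|N(X)|\ge r$ whenever $X_0\subseteq X\subseteq X_n$.*

By Menger's theorem, a linked chain has $r$ disjoint paths from $N(X_0)$ to $N(X_n)$ in $G[N[X_n]\setminus X_0]$. We call them *tracks*. Each track meets each $N(X_i)$ in exactly one vertex. It lies in $X_i$ before that vertex and outside $N[X_i]$ after it.

**Lemma 1.** *For every $\theta$-chain $(X_i)$ of length $(2m+1)^{\theta+1}$ there is a linked $\theta$-chain $Y_0,\dots,Y_m$ such that, for each $j<m$, some $i$ satisfies $Y_j\subseteq X_i\subsetneq X_{i+1}\subseteq Y_{j+1}$.*

*Proof.* For an interval $[a,b]$ of indices, let $\kappa[a,b]$ be the minimum of $|N(X)|$ over $X_a\subseteq X\subseteq X_b$. Divide the current interval, initially the whole one, into $2m+1$ blocks of equal length. If some block has a larger value of $\kappa$, continue with that block. This happens at most $\theta$ times. When it no longer happens, choose a minimizing set in every second block. $\square$

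## 3 Path-width Bounds for the Necessary Vertices

We first strengthen Theorem 1 from tree-width to path-width. For vital linkages this was done in [16]. We need it for unique linkages, so we include a proof.

**Lemma 2.** *Let $X,Y\subseteq V(H)$ have size $r\ge1$. Suppose that $H$ has $r$ disjoint $X$–$Y$ paths, and that every such family covers $V(H)$. Then $\mathbf{pw}(H)<2r$.*

*Proof.* Fix such paths $P_1,\dots,P_r$, starting at $x_1,\dots,x_r$. Let $X^+$ be the set of their second vertices. By induction on $|V(H)|$, we find a path decomposition with bags of size at most $2r$ whose first bag contains $X\cup X^+$. If some $P_i$ is trivial, we delete $x_i$, apply induction, and add $x_i$ to every bag. So assume that no $P_i$ is trivial.

Suppose that every $x_i$ has a neighbour $z_i\notin X\cup X^+$, say on $P_{f(i)}$. Take a cycle of the map $f$. For each $i$ on this cycle, replace $P_i$ by the edge $x_iz_i$ followed by the part of $P_{f(i)}$ from $z_i$ on. The resulting $r$ disjoint paths miss a vertex of $X^+$, a contradiction.

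So some $x_i$ has all its neighbours in $X\cup X^+$. Apply induction to $H-x_i$, with $x_i$ replaced in $X$ by its successor, and put the bag $X\cup X^+$ in front. $\square$

**Lemma 3.** *There is a computable function $w_1$ such that, if $G$ has a unique linkage $L$ of at most $p$ paths with $V(L)=V(G)$, then $\mathbf{pw}(G)\le w_1(p)$.*

*Proof.* By Theorem 1, $G$ has a rooted tree decomposition with bags of size at most $t=w_0(p)+1$. Call a node $u$ *deep* if $\mathbf{pw}(G[X_u])\ge2t$, and *branching* if it has two deep children.

Suppose that every downward path has at most $n$ branching nodes. Then $\mathbf{pw}(G)<(n+3)t$, by induction on $n$: use the bags of a maximal downward path of deep nodes, and insert the decompositions of the subtrees that hang from it.

Hence, if $\mathbf{pw}(G)$ is large, some downward path has many branching nodes. This gives a long $t$-chain $(X_i)$ in which each $X_{i+1}\setminus N[X_i]$ induces a graph of path-width at least $2t$. By Lemma 1, there is a long linked chain $(Y_j)$ with the same property. Choose its tracks so that they cover as few vertices as possible. By Lemma 2, they induce a graph of path-width less than $2t$. So each $Y_{j+1}\setminus N[Y_j]$ has a vertex that lies on no track.

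Let $L_j$ be the graph on $N[Y_j]$ formed by the edges of $L$ with an end in $Y_j$. Name the vertices of $N(Y_j)$ by their tracks. The *type* of $j$ records:

* which ends of paths of $L$ lie in $Y_j$, and which lie at each vertex of $N(Y_j)$;
* the degree in $L_j$ of each vertex of $N(Y_j)$;
* which of these ends and vertices lie in a common component of $L_j$.

The number of types is bounded in terms of $p$, so there are $i<j$ of the same type. In $L$, replace $L_j$ by $L_i$. For each vertex of $N(Y_i)$ of degree one in $L_i$, add the part of its track from $N(Y_i)$ to $N(Y_j)$. Since the types agree, the result is a linkage equivalent to $L$. It misses a vertex of $Y_j\setminus N[Y_i]$, a contradiction. $\square$

The next lemma is our form of the minimality argument of [1, 10].

**Lemma 4.** *Let $L$ be a linkage of at most $p$ paths in $G$, and let $(B_x)$ be a model in $G$ of a graph of path-width greater than $w_1(p)$. Then some linkage equivalent to $L$ is disjoint from some $B_x$.*

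*Proof.* Take a counterexample with $|V(G)|$ minimum. By Lemma 3, some linkage $L'$ equivalent to $L$ misses a vertex $u$. If $u$ is in no branch set, delete it. If $u\in B_x$, then $B_x\neq\{u\}$, because $L'$ meets $B_x$. In this case contract an edge of $G[B_x]$ at $u$.

In both cases $L'$ and the model survive in the smaller graph. So that graph has a linkage equivalent to $L'$ that avoids a branch set. This linkage lifts to one in $G$ that avoids the same branch set, a contradiction. $\square$

**Lemma 5.** *There is a constant $w$, computable from $h$, with the following property. Let $G\notin\mathcal C$, and let $C_1,\dots,C_m$ be disjoint connected sets, each meeting every witness in $G$. Let $G^*$ arise by contracting each $C_i$ to a vertex, and let $Y$ be the set of these vertices. Then $\mathbf{pw}(G^*,Y)\le w$.*

*Proof.* Let $T$ be a tree of path-width greater than $w_1(h)+h$, and put $w=2|V(T)|-2$. If the conclusion fails, Theorem 2 gives a model of $T$ in $G$ in which every branch set contains some $C_i$.

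Take a witness $Z$. Delete its branch vertices from $G$, and discard the at most $h$ branch sets that contain them. What remains of $Z$ is a linkage of at most $h$ paths. By Lemma 4, an equivalent linkage avoids one of the remaining branch sets. Restoring the branch vertices gives a witness that avoids some $C_i$, a contradiction. $\square$

## 4 Size Bounds for the Obstructions

Throughout this section, $G$ is an obstruction of $\mathcal A_k(\mathcal C)$. Thus $G$ has no transversal of size at most $k$, while every proper minor of $G$ has one.

**Definition 2.** *A $t$-context is a graph $\Gamma$ with at most $t+h$ edges, whose vertices are the indices $1,\dots,t$ and at most $h$ others, together with a set of blocked indices. Let $H$ be a graph with a list $u_1,\dots,u_t$ of vertices, possibly with repetitions. The graph $\Gamma\oplus H$ is obtained by identifying each $i$ with $u_i$, and then deleting $u_i$ for every blocked $i$.*

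Let $n(t)=2^{O(t\log t)}$ bound the number of contexts with at most $t$ indices.

**Observation 1.** *Let $H$ be an induced subgraph of $G$ whose list includes every vertex of $H$ with a neighbour outside $H$. Every witness $Z$ in $G$ defines a context $\Gamma_Z$ with $\Gamma_Z\oplus H\notin\mathcal C$, as follows. Keep the part of $Z$ outside $H$, together with its edges to the list. Suppress the subdividing vertices outside $H$, and block $i$ when $u_i\notin V(Z)$.*

We first show that $G$ has no long chains.

**Lemma 6.** *Every $\theta$-chain in $G$ has length less than some $\nu(\theta)=2^{O(k\theta^2\log\theta)}$.*

*Proof.* Let $n=n(2\theta)$ and $m=2(n+1)^{k+1}$. By Lemma 1, it suffices to exclude a linked $\theta$-chain $Y_0,\dots,Y_m$. Fix its $r$ tracks.

For $a\le c$, let $G[a,c]$ be the subgraph induced by $N[Y_c]\setminus Y_a$. Its list consists of $N(Y_a)$ followed by $N(Y_c)$, each in the order of the tracks. Let $\Phi[a,c]$ be the set of $2r$-contexts $\Gamma$ with $\Gamma\oplus G[a,c]\notin\mathcal C$. If $a\le b\le c$, then contracting tracks shows that $\Gamma\oplus G[b,c]$ is a minor of $\Gamma\oplus G[a,c]$. Hence $\Phi[b,c]\subseteq\Phi[a,c]$, and for fixed $c$ the set $\Phi[a,c]$ takes at most $n+1$ values. Starting with $[a_0,b_0]=[0,m]$, we can therefore choose nested intervals with $a_{k+1}<b_{k+1}$ and
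$$\Phi[a_{j+1},b_j]=\Phi[b_{j+1},b_j]\qquad(0\le j\le k).\tag{1}$$

Take $v\in Y_{b_{k+1}}\setminus Y_{a_{k+1}}$. If $v$ lies on no track, let $G'=G-v$. Otherwise let $G'$ arise by contracting the edge from $v$ to its successor on its track, and name the new vertex after that successor. The graph $G'$ has a transversal $S$ with $|S|\le k$, which we regard as a subset of $V(G)\setminus\{v\}$.

The $k+1$ sets $Y_{b_j}\setminus Y_{b_{j+1}}$ are disjoint, so $S$ misses one of them. For this $j$, put
$$a=a_{j+1},\qquad b=b_{j+1},\qquad c=b_j,\qquad R=Y_b\setminus Y_a .$$
Call a track *hit* if it meets $S\cap R$. Let $S^*$ consist of $S\setminus R$ and the vertex in $N(Y_a)$ of each hit track. Then $|S^*|\le k$, so $G-S^*$ contains a witness $Z$. Let $\Gamma=\Gamma_Z$ be its context for $G[a,c]$. By (1), $\Gamma\oplus G[b,c]\notin\mathcal C$.

We show that $\Gamma\oplus G[b,c]$ is a minor of $G'-S$, which is a contradiction. The part of $Z$ outside $G[a,c]$ avoids $S$. So does every vertex of $G[b,c]$ that survives the gluing, because it lies in $Y_c\setminus Y_b$ or in $N(Y_c)\cap V(Z)$. Consider a track whose vertex in $N(Y_b)$ survives. Its first index is not blocked, so its vertex in $N(Y_a)$ belongs to $Z$, and the track is not hit. Its part from $N(Y_a)$ to $N(Y_b)$ therefore avoids $S$. Contracting all such parts exhibits $\Gamma\oplus G[b,c]$ as a minor of $G-S$. Since $v\in R$, this minor either does not use $v$ or contracts the edge from $v$ to its successor. So it is a minor of $G'-S$. $\square$

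The next lemma finds, among many sets with small neighbourhoods, one that no witness needs.

**Lemma 7.** *There is $\mu(\theta)=2^{O(k\theta^2\log\theta)}$ with the following property. Let $|N(X)|\le\theta$, and let $C_1,\dots,C_{\mu(\theta)}$ be disjoint connected subsets of $X$ with $|N(C_i)|\le\theta$. Then there is an index $i$ such that, for every witness $Z$ in $G$, the set $(V(Z)\cup X)\setminus C_i$ contains a witness.*

*Proof.* Let $H=G[N[X]]$, with list $N(X)$. Fix a context $\Gamma$ with $\Gamma\oplus H\notin\mathcal C$. Call $C_i$ *necessary* if it meets every witness in $\Gamma\oplus H$. Contract the necessary sets, and take the path decomposition $B_1,B_2,\dots$ of width at most $w$ given by Lemma 5.

Let $A_j$ consist of the vertices that occur only in bags before $B_j$, the components assigned to those earlier bags, and the contracted vertices in $B_j$. Let $X_j$ be the corresponding subset of $X$. The sets $X_j$ increase with $j$. In $G$, every neighbour of $X_j$ lies in $N(X)$, or is an uncontracted vertex of $B_j$, or is a neighbour of a set $C_i$ contracted to a vertex of $B_j$. Hence $|N(X_j)|\le(w+2)\theta$.

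Each $X_j$ contains at most $w+1$ necessary sets that its predecessor does not contain. By Lemma 6, at most $(w+1)\,\nu((w+2)\theta)$ sets are necessary for $\Gamma$. Choose $\mu(\theta)$ larger than $n(\theta)$ times this number. Then some $C_i$ is necessary for no such context.

For a witness $Z$, we get $(\Gamma_Z\oplus H)-C_i\notin\mathcal C$. This graph is a minor of $G[(V(Z)\cup X)\setminus C_i]$. $\square$

From now on, put
$$\gamma=2h+2w+4,\qquad\theta=\gamma(k+1)^2+2w+2,$$
and fix a normalized rooted tree decomposition of $G$ given by Theorem 3 for this $\theta$.

We define the *rank* of its nodes. Every node has rank at least $0$. A node has rank at least $j+1$ if it has $\mu(\theta)$ pairwise incomparable proper descendants of rank at least $j$. Ranks do not increase along a downward path. A *layer* is a maximal subtree whose nodes all have the same rank.

**Lemma 8.** *The root has rank at most $k$, and every layer has at most $\mu(\theta)(\nu(\theta)+1)$ nodes.*

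*Proof.* Suppose that the root has rank at least $k+1$. Apply Lemma 7 repeatedly to the sets $X_t$, losing at most one in rank each time. We obtain non-empty sets $V(G)=X^0\supseteq X^1\supseteq\dots\supseteq X^{k+1}$ such that, for every $j\le k$ and every witness $Z$, the set $(V(Z)\cup X^j)\setminus X^{j+1}$ contains a witness.

Take $v\in X^{k+1}$ and a transversal $S$ of $G-v$ with $|S|\le k$. Then $S$ misses some $X^j\setminus X^{j+1}$. The graph $G-S$ contains a witness $Z$. The set $(V(Z)\cup X^j)\setminus X^{j+1}$ contains a witness and avoids $S\cup\{v\}$, a contradiction.

By the definition of rank, a layer has at most $\mu(\theta)$ leaves. By Lemma 6, a downward path has at most $\nu(\theta)+1$ nodes. The second assertion follows. $\square$

Let $\beta$ be a bag. The *items* of $\beta$ are the vertices of $\beta$ and the components of $G-\beta$. In particular, if $t$ is a child of the node of $\beta$, then $X_t$ is an item. A connected set $W$ is *small* for $\beta$ if $|N(W)|\le\theta$ and $|N[W]\cap\beta|\le2\theta$. Two items are *close* if some small set meets both.

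**Lemma 9.** *Every item of $\beta$ is close to at most $D=2^{O(k\theta^3\log\theta)}$ items.*

*Proof.* Contract every component of $G-\beta$ to a vertex, obtaining a graph whose vertices are the items. The contracted vertices are pairwise non-adjacent and have degree at most $\theta$.

Let $W$ be small and $u\in W\cap\beta$. Then $u$ has at most $2\theta$ neighbours in $\beta$. At most $\theta$ components meet $N(W)$. Every other component adjacent to $u$ lies inside $W$, and so has its neighbourhood in $N[W]\cap\beta$. Adding these components one at a time gives a $2\theta$-chain. Hence there are at most $\nu(2\theta)$ of them.

It follows that close items are joined by a path with at most $4\theta+1$ vertices, all of degree at most $3\theta+\nu(2\theta)$. Counting such paths gives the bound. $\square$

We can now prove the bound for minors.

**Theorem 4.** *For every minor-closed class $\mathcal C$, every obstruction of $\mathcal A_k(\mathcal C)$ has $2^{O(k^9\log k)}$ vertices.*

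*Proof.* For each vertex $v$, a transversal of $G-v$ of size at most $k$, together with $v$, is a transversal of $G$. So the minimum transversals of $G$ have size $k+1$, and they cover $V(G)$. It suffices to bound their number. List the vertices of each minimum transversal in some order, and refer to the positions in this list as *coordinates*.

The *address* of a vertex $v$ is defined as follows. Walk from the root to the highest node whose bag contains $v$. For each layer on the way, write down the first and the last node visited in it, even if they coincide. At the end, write down $v$. By Lemma 8, an address has at most $2k+3$ entries.

Encode a minimum transversal by the set of triples $(a,i,x)$ such that $x$ is the $i$-th entry in the address of its $a$-th vertex. These sets have size at most $s=(k+1)(2k+3)$. Let $m$ be the least integer exceeding both $\mu(\theta)(\nu(\theta)+1)$ and $\gamma(k+1)((k+1)D+1)$. As $\theta=O(k^2)$, we have
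$$m=2^{O(k^7\log k)}\qquad\text{and}\qquad s!\,m^s=2^{O(k^9\log k)}.$$
Suppose that there are more than $s!\,m^s$ minimum transversals. Then there is a family $\mathcal S$ of $m$ of them whose encodings form a sunflower.

*Claim* 1. For each coordinate $a$, either all members of $\mathcal S$ have the same $a$-th vertex, or there is a bag $\beta_a$ such that their $a$-th vertices lie in pairwise distinct items of $\beta_a$.

*Proof of Claim 1.* If the $m$ addresses are not all equal, let $i$ be the first position at which they are not. By the sunflower property, the $i$-th entries are pairwise distinct. We have $i>1$, since every address starts with the root. If $i$ were even, these entries would be $m$ nodes of one layer, contrary to Lemma 8. So $i$ is odd. The previous entry is a common node $t$, and each $i$-th entry is a child of $t$ or a vertex of its bag. Take $\beta_a$ to be that bag. $\square$

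Call the coordinates of the second kind *free*. Let $K$ be the set of common vertices in the other coordinates. The members of $\mathcal S$ are distinct, so some coordinate is free and $|K|\le k$. Hence $G-K$ contains a witness.

Say that two members of $\mathcal S$ *conflict* if, for some free coordinate $a$, their $a$-th vertices lie in close items of $\beta_a$. By Lemma 9, each member conflicts with at most $(k+1)D$ others. Choose $\gamma(k+1)$ members, no two of which conflict, and let $U$ be their union. Then $K\subseteq U$ and $|U|\le\gamma(k+1)^2$.

Choose a witness $Z$ in $G-K$ for which $Y=V(Z)\cap U$ is inclusion-minimal, and let $G_0=G-(U\setminus Y)$. Every witness in $G_0$ contains all of $Y$. By Lemma 5, $(G_0,Y)$ has a path decomposition $B_1,B_2,\dots$ of width at most $w$.

Each chosen transversal meets $Z$ in a free coordinate. So there is a free coordinate $a$ such that $Z$ contains the $a$-th vertices of $\gamma$ chosen transversals. Mark these vertices. Deleting the branch vertices of $Z$ leaves at most $h$ disjoint paths. Pairing consecutive marked vertices along them, we obtain $(\gamma-2h)/2=w+2$ disjoint paths in $G_0$, each with two marked ends.

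Each of these paths meets a non-empty interval of bags, and no bag meets all of them. Hence two of them have disjoint intervals. For each of these two, with interval $[i,j]$, take the component of $G_0-(B_{i-1}\cup B_{j+1})$ that contains it, where bags outside the range are empty. Call the two components $W$ and $W'$. They meet no common bag, and therefore they are disjoint. In $G$, each has at most $|U|+2(w+1)\le\theta$ neighbours.

One of $W,W'$ is small for $\beta_a$. Otherwise Theorem 3 gives $|\beta_a\setminus W|\le\theta$ and $|\beta_a\setminus W'|\le\theta$. Then $|\beta_a|\le2\theta$, and both are small after all. This small set contains two marked vertices. So two chosen transversals conflict, a contradiction. $\square$

## 5 The Immersion Ordering

In this section graphs are loopless and may have parallel edges. An *immersion model* of $H$ in $G$ consists of distinct branch vertices, one for each vertex of $H$, and edge-disjoint paths between them, one for each edge of $H$.

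Let $\mathcal C$ be an immersion-closed class. It has finitely many obstructions [17]. Let $h\ge|V(F)|+|E(F)|$ for each of them. Let $\mathcal E_k(\mathcal C)$ be the class of graphs that belong to $\mathcal C$ after the deletion of at most $k$ edges. It is immersion-closed.

A *witness* is now an immersion model of an obstruction of $\mathcal C$, and a *transversal* is a set of edges that meets every witness. Let $G$ be an immersion obstruction of $\mathcal E_k(\mathcal C)$. Following [10], we work in its line graph $\Lambda$. Thus sets of edges take the place of sets of vertices, and connectivity and neighbourhoods refer to $\Lambda$. The edges of a witness form at most $h$ disjoint paths of $\Lambda$. Lemmas 5, 6 and 7 are the only ones that need to be revisited.

**Lemma 10.** *Lemmas 5, 6 and 7 hold in line graphs for these witnesses, with bounds of the same form.*

*Proof.* *Lemma 5.* The paths of a witness form a linkage in the line graph. In an equivalent linkage, each path is the edge set of a connected subgraph that contains the two relevant branch vertices. So an equivalent linkage again contains a witness, and Lemma 4 and Theorem 2 apply as before.

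*Lemma 6.* For $Y\subseteq V(G)$, let $\delta(Y)$ be the set of edges with exactly one end in $Y$. We first bound the chains of vertex sets with $|\delta(Y)|\le\theta$. Lemma 1 holds with $\delta$ in place of $N$, with the same proof. A linked chain $(Y_j)$ now has $r$ edge-disjoint paths as tracks, each containing exactly one edge of every $\delta(Y_j)$.

Let $G[a,c]$ consist of $G[Y_c\setminus Y_a]$ and the edges of $\delta(Y_a)\cup\delta(Y_c)$. The $2r$ ends of these edges that lie outside $Y_c\setminus Y_a$ are left dangling, and are named by their sides and tracks. A context is a graph with at most $2r+h$ vertices and $h(2r+h)$ edges, together with a choice, for each dangling end, either of a vertex to receive it or of being blocked. Gluing deletes loops and edges with a blocked end. There are $2^{O(\theta\log\theta)}$ contexts.

A witness defines a context as follows. Outside $Y_c\setminus Y_a$, keep the branch vertices and the ends of the edges of $\delta(Y_a)\cup\delta(Y_c)$. Replace each outside subpath of the witness between consecutive kept vertices by an edge. Block the ends of the edges that the witness does not use.

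Replacing parts of tracks by single edges shows that $\Phi[b,c]\subseteq\Phi[a,c]$ for $a\le b\le c$. So we obtain intervals satisfying (1). Take $v\in Y_{b_{k+1}}\setminus Y_{a_{k+1}}$. Let $G'$ arise by replacing the two edges of each track at $v$ by a single edge, named after the later of the two, and then deleting $v$. This is a proper immersion of $G$, so it has a transversal $S$ with $|S|\le k$.

Write $E_i=E(G[Y_i])$. Choose $j$ such that $S$ misses $E_{b_j}\setminus E_{b_{j+1}}$. Define $a,b,c$ as before, and put $R=E_b\setminus E_a$. Let $S^*$ consist of $S\setminus R$ and the edge in $\delta(Y_a)$ of each track that meets $S\cap R$. There is a witness in $G-S^*$, and its context $\Gamma$ satisfies $\Gamma\oplus G[b,c]\notin\mathcal C$.

As before, the outside part of the witness and the surviving edges of $G[b,c]$ avoid $S$. So does the part from $\delta(Y_a)$ to $\delta(Y_b)$ of every track whose edge in $\delta(Y_b)$ survives. Replacing these parts by single edges immerses $\Gamma\oplus G[b,c]$ in $G-S$, using $v$ only as an inner vertex of tracks. Hence it is immersed in $G'-S$, a contradiction.

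Now let $(X_i)$ be a $\theta$-chain in $\Lambda$, and let $V_i$ be the set of ends of the edges in $X_i$. Then $\delta(V_i)\subseteq N(X_i)$. If $i<j$ and $V_i=V_j$, then $X_j\subseteq N[X_i]$, so at most $\theta+1$ indices give the same set $V_i$. The bound for $\Lambda$ follows, with an extra factor $\theta+1$.

*Lemma 7.* Let $X$ be a set of edges with $|N(X)|\le\theta$. Let $B$ be the set of vertices incident with edges both in $X$ and outside $X$, so that $|B|\le2\theta$. A context is now a graph on $B$ and at most $h$ further vertices, with at most $h(2\theta+h)$ edges. It is glued along $B$ to the graph formed by $X$.

A witness defines such a context. Keep $B$ and the branch vertices not incident with $X$, and replace each subpath that avoids $X$ and joins consecutive kept vertices by an edge. There are $2^{O(\theta\log\theta)}$ contexts. The proof of Lemma 7 now applies in the line graph of each glued graph. $\square$

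**Theorem 5.** *For every immersion-closed class $\mathcal C$, every immersion obstruction of $\mathcal E_k(\mathcal C)$ has $2^{O(k^9\log k)}$ vertices and edges.*

*Proof.* The proofs of Lemmas 8 and 9 and of Theorem 4 use only the following facts:

* Theorem 3 and Lemmas 5, 6 and 7 hold;
* there is no transversal of size at most $k$, but there is one after any single element is deleted;
* a witness consists of at most $h$ disjoint paths and at most $h$ further elements.

By Lemma 10, all of these hold in $\Lambda$, with the edges of $G$ as the elements. This bounds $|E(G)|$. The isolated vertices of $G$, added one at a time, form a chain with $\delta(Y)=\emptyset$. Their number was therefore bounded in the proof of Lemma 10. $\square$

All constants above are computable from the obstructions of $\mathcal C$. Testing every graph up to the stated size gives the following.

**Corollary 1.** *Given $k$ and the obstruction set of a minor-closed (immersion-closed) class $\mathcal C$, the obstruction set of $\mathcal A_k(\mathcal C)$ (of $\mathcal E_k(\mathcal C)$) can be computed in time $2^{2^{O(k^9\log k)}}$.*

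## 6 Conclusions and further work

We proved single-exponential bounds on the obstructions for $k$ vertex deletions to a minor-closed class, and for $k$ edge deletions to an immersion-closed class. The Unique Linkage Theorem is used with at most $h$ paths, so it affects only the hidden constants. We made no attempt to optimize the exponent $9$.

We do not prove a polynomial bound, and we do not know whether one holds for every $\mathcal C$. Our argument is exponential in three places: the length of chains, the number of contexts, and the Sunflower Lemma. A polynomial bound would need a replacement for each of them.

Finally, the proof of Theorem 4 shows that an obstruction has few minimum transversals, but it does not find them. Making this step algorithmic might give a common treatment of the two deletion problems in time $2^{\mathrm{poly}(k)}n^{O(1)}$ that avoids flat walls.
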